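# The Kodaira dimension and singularities of moduli of principal bundles on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth complex projective surface and $G$ a simple algebraic group. We prove the following about semistable principal $G$-bundles on $X$ with large second Chern class.

(A) For every $X$ and every prescribed $k$, their moduli stack is a local complete intersection with $k$-rational singularities.

(B) Suppose that $X$ is of general type, and that $G$ is simply connected or $K_X$ is ample. Then every component of the moduli scheme of stable $G$-bundles is of general type. No assumption on $p_g(X)$ is made.

(C) The conclusion of (B) holds, whatever the Chern class, for any component that contains a bundle satisfying one cohomology vanishing. The proof needs no information on the singularities of a compactification.

## 1. Introduction

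Let $G$ be a simple algebraic group and $X$ a polarized smooth projective surface over $\mathbb C$. The $\mu$-stable principal $G$-bundles on $X$ with given Chern classes have a quasi-projective coarse moduli scheme [GS]. For $G=SL_2$ it is open in the moduli scheme studied by Yamada [Y1]. The questions asked there make sense for every $G$.

**Question 1.1.** (1) How bad can the singularity of the moduli space be at an obstructed bundle?
(2) What is the Kodaira dimension of the moduli space?

We treat both in the following generality.

**Setting 1.2.** $X$ is a smooth projective surface over $\mathbb C$, and $\mathcal O(1)=\mathcal O(H)$ is very ample. Slopes are taken with respect to $H$. The group $G$ is connected, its Lie algebra $\mathfrak g$ is simple, and $N=\dim\mathfrak g$. For a $G$-bundle $P$ we put $\Delta(P)=c_2(\operatorname{ad}P)$. For $SL_r$ this equals $2rc_2$.

A bundle $P$ is $\mu$-semistable if and only if $\mu_{\max}(\operatorname{ad}P)=0$ [RR]. Our answer to (1) allows any fixed amount of instability.

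**Theorem 1.3** (Theorem 4.1). *Given $k\ge0$ and $\mu_0\ge 0$, there is $\Delta_0$ with the following property. At every $P$ with $\mu_{\max}(\operatorname{ad}P)\le\mu_0$ and $\Delta(P)\ge\Delta_0$, the stack $\operatorname{Bun}_G(X)$ is a local complete intersection of dimension $\Delta(P)-N\chi(\mathcal O_X)$ with $k$-rational singularities.*

Here $k$-rationality is the notion of Friedman and Laza [FL]. For $k=0$ it means rational singularities, which for a local complete intersection is the same as canonical singularities. The condition gets stronger as $k$ grows, and a fixed singular local complete intersection fails it for large $k$.

On certain elliptic surfaces, Yamada found obstructed rank-two bundles $E$, for every large $c_2$, at which the equation of the moduli scheme has quadratic part of rank one [Y1, Theorem 1.4]. Whether these points are canonical was left undecided; see also [Y2, Problem 2.1]. These bundles are extensions of $\mathcal O(-D)\otimes I_Z$ by $\mathcal O(D)$, where $D$ lies in finitely many numerical classes [Y1, Section 9]. So their instability is bounded for any fixed $H$, and Theorem 1.3 gives the following.

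**Observation 1.4.** For large $c_2$ these singular points are canonical, and even $k$-rational.

### 1.1. The birational type of the moduli scheme

Let $X$ be of general type. The curves contracted by the map to its canonical model are smooth and rational. Consider the condition

> (T) $P$ is topologically trivial on each of these curves.

It is automatic when $G$ is simply connected, and vacuous when $K_X$ is ample.

**Theorem 1.5** (Theorem 7.3). *Let $X$ be of general type. Let $M$ be an irreducible component of the moduli scheme of $\mu$-stable $G$-bundles whose members satisfy* (T).

*(1) There is an integer $n_1$, depending only on $X$, $H$ and $N$, such that $M$ is of general type whenever some $P\in M$ satisfies $H^2(X,\operatorname{ad}P(-n_1))=0$.*

*(2) There is $\Delta_1$, depending only on $X$, $H$ and $G$, such that $M$ is of general type whenever its members have $\Delta\ge\Delta_1$.*

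For vector bundles, one can hope to compute the Kodaira dimension on the Gieseker compactification, whose deformation theory is as good at the boundary as in the interior. For general $G$ no such description of the compactifications of [GS] and [Ba] is available to us. We therefore take an arbitrary smooth compactification $Y$ and estimate $K_Y\cdot T$ on curves $T\subset Y$.

Three things can lower this number: bubbling, finite automorphism groups of limit bundles, and obstructions. We show that bubbling costs nothing, and that the other two are controlled by the length of one torsion sheaf on $T$. Restriction to a curve in $|nH|$ then bounds this length by $O(1/n)$ times the main term. This gives, for surfaces of general type, a method of the kind asked for in [Y2, Problem 2.2].

We do not compute the Kodaira dimension when $\kappa(X)\le1$ or when (T) fails.

### 1.2. Contents of this paper

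Section 2 lists the known results that we use. Section 3 shows that few jets of $G$-bundles carry a twisted section of the adjoint bundle, and Section 4 deduces Theorem 1.3. Section 5 concerns the restriction of a general bundle to curves. Section 6 bounds $K_Y\cdot T$ from below, and Section 7 proves Theorem 1.5. Sections 5–7 use Sections 3 and 4 only to pass from part (1) of that theorem to part (2).

### 1.3. Background and earlier work

Generic smoothness of moduli of sheaves for large $c_2$ is due to Donaldson [Do] and Zuo [Z] in rank two, and to Gieseker–Li [GL] and O'Grady [OG1] in general. Li [Li] proved that rank-two moduli spaces on a minimal surface of general type are of general type for large $c_2$, assuming that there is a reduced canonical curve and that the dimension is even. O'Grady [OG2] extended this to some cases of higher rank. Both use holomorphic two-forms, so both need $p_g>0$. Yamada [Y1] treated certain elliptic surfaces with $p_g=0$, by a criterion for canonical singularities in terms of the quadratic parts of the equations. For general $G$, Balaji [Ba] proved semistable reduction and the existence of stable bundles with large Chern classes.

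Several ideas below are borrowed.

- Differentiating a section of the adjoint bundle at a general point of a family goes back to Donaldson and Zuo. We do this in jet schemes.
- The use of jets to detect rational singularities is due to Mustață [Mus]. It has been applied to other moduli spaces by Budur [Bu] and by Glas and Hase-Liu [GH].
- Proposition 5.3 is a variant of classical statements on general bundles on curves; compare [La].
- Lemma 6.1 is an instance of the valuative criterion with root stacks; see [BIS].
- Claim 6.4 is a local form of Mumford's argument that two-forms induced by algebraic cycles are regular [Mu1]. Claim 6.5 is a weight count of Reid–Tai type.
- Lemma 7.2 is modelled on [BDPP].

**Notation.** Put $A_m=\mathbb C[t]/(t^m)$. The length $\ell(E)$ of an $A_m$-module is its dimension over $\mathbb C$. A section of a bundle on $W\times\operatorname{Spec}A_m$ is *primitive* if it is nonzero modulo $t$. We omit the factor $\operatorname{Spec}A_m$ in cohomology groups. A *$\mathfrak g$-bundle* is a bundle of Lie algebras with fibre $\mathfrak g$. The Killing form identifies it with its dual.

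## 2. Background materials

### 2.1. Sheaves on curves and surfaces

**Fact 2.1.** (See [HL, Sections 3.1, 3.3, 7.1, 7.3 and 8.2] for (1), (2), (4) and (5).)

(1) (Le Potier–Simpson) For a torsion-free sheaf $F$ on $X$, the number $h^0(F)$ is bounded in terms of $X$, $H$, the rank of $F$ and an upper bound for $\mu_{\max}(F)$.

(2) (Flenner) If $l$ exceeds a bound depending on $X$, $H$ and the rank, a $\mu$-semistable sheaf stays semistable on a general curve in $|lH|$. Also, tensor products of semistable bundles are semistable.

(3) (Clifford) If $W$ is a bundle on a smooth curve of genus $g$ with $\mu_{\max}(W)\le d$, where $d\ge0$, then $h^0(W)\le\operatorname{rk}W\cdot\max(d/2+1,\ d+1-g)$.

(4) (Bogomolov) Let $F$ be a torsion-free sheaf on a smooth projective surface fibred over a curve. If $F$ is semistable on the general fibre, then $\operatorname{ch}_2(F)\le c_1(F)^2/(2\operatorname{rk}F)$.

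(5) (Le Potier, Li) Fix a rank and $c_2$. There is a projective scheme $M^{\mu ss}$, with an ample line bundle, to which every flat family of $\mu$-semistable sheaves with these invariants and trivial determinant maps. Non-isomorphic $\mu$-stable bundles have distinct images. For a family $\mathcal F$ over a smooth projective curve with $c_1(\mathcal F)\equiv0$, the ample bundle pulls back with degree a fixed positive multiple of $c_2(\mathcal F)\cdot H$.

### 2.2. Moduli of principal bundles

The stack $\operatorname{Bun}_G(X)$ is algebraic and locally of finite type. A *chart* at $P_0$ is a smooth morphism $S\to\operatorname{Bun}_G(X)$ from a scheme of finite type, with a point $0\in S$ over $P_0$. Let $J_m(S)$ be the space of $A_m$-points of $S$ centred at $0$. For $\gamma\in J_m(S)$, let $V_\gamma$ be the adjoint bundle on $X\times\operatorname{Spec}A_m$. Put $V_0=\operatorname{ad}P_0$.

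**Fact 2.2** (deformation theory). Put $e=\dim T_0S$ and $b=h^2(V_0)$, and let $\rho$ be the relative dimension of the chart. Near $0$, the scheme $S$ is cut out by $b$ functions $f=(f_1,\dots,f_b)$ in a smooth variety $S^+$ of dimension $e$. For $\gamma\in J_m(S)$, the Jacobian matrix $Df(\gamma):A_m^e\to A_m^b$ fits in an exact sequence
$$0\to H^0(V_\gamma)\to A_m^{\rho}\to\ker Df(\gamma)\to H^1(V_\gamma)\to0 .$$
The obstruction to extending a twisted section $\psi$ of $V_\gamma$ in the direction $\alpha\in H^1(V_\gamma)$ is $[\alpha,\psi]$.

Codimensions of subsets of $J_m(S)$ are always measured in $J_m(S^+)\cong\mathbb C^{e(m-1)}$.

**Fact 2.3** ([Ra1], [Ra2]). For a smooth projective curve $C$, the stack $\operatorname{Bun}_G(C)$ is smooth, and its components correspond to topological types. If $g(C)\ge2$, semistable bundles are dense. If $C=\mathbb P^1$, the trivial bundle is open and dense in its component.

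**Fact 2.4** ([GS]). Fix $\Delta$. There are a scheme $R$ with an action of a group $\Gamma=SL_w$, and an equivariant flat family of $\mu$-semistable torsion-free sheaves on $X$ parametrized by $R$, with the following properties.

- On its locally free locus the family is an equivariant $\mathfrak g$-bundle.
- The good quotient $R/\!/\Gamma$ exists and is projective.
- Every family of adjoint bundles of $\mu$-stable $G$-bundles with invariant $\Delta$ is, locally on the base, pulled back from $R$.

### 2.3. Jets and singularities

**Fact 2.5.** (1) ([ELM]) Let $\mathfrak a$ be an ideal on a smooth variety $W$, and let $x\in V(\mathfrak a)$. Suppose that, for all sufficiently large and divisible $m$, the $A_m$-points of $V(\mathfrak a)$ centred at $x$ have codimension at least $cm$ among those of $W$. Then $\operatorname{lct}_x(\mathfrak a)\ge c$. In particular, $V(\mathfrak a)$ has codimension at least $c$ at $x$.

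(2) ([CKM, Theorem 1.2]) The minimal exponent of a nonzero function $g$ with Jacobian ideal $J_g$ satisfies $\tilde\alpha(g)\ge\operatorname{lct}((g)+J_g^2)\ge\frac12\operatorname{lct}(J_g)$.

(3) ([CDMO, Theorem 1.1], [CDM, Theorem 1.1]) Let $f_1,\dots,f_b$ define a subscheme $S$ of pure codimension $b$ in a smooth variety $S^+$. Consider $g=\sum y_if_i$ on $S^+\times(\mathbb C^b\setminus0)$. If $\tilde\alpha(g)>k+b$, then $S$ is reduced and has $k$-rational singularities.

### 2.4. Modules over $A_m$

Let $F$ be a bundle on $W\times\operatorname{Spec}A_m$, with $W$ projective, and let $F_0$ be its reduction modulo $t$. The cohomology of $F$ is computed by a complex of free $A_m$-modules of ranks $h^i(F_0)$, compatibly with base change. Thus $H^i(F)$ has at most $h^i(F_0)$ generators, and $\chi(F)=m\chi(F_0)$.

For a finite $A_m$-module $E$, let $\nu_a(E)$ be the number of its cyclic summands of length greater than $a$. This is the minimal number of generators of $t^aE$, so it does not increase on passing to submodules. The number of free summands is $\nu_{m-1}(E)$. For $E'\subset E$ we have
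$$\nu_{a+a'}(E)\le\nu_a(E')+\nu_{a'}(E/E').\tag{2.1}$$
Indeed, if $E_1$ is generated by lifts of generators of $t^{a'}(E/E')$, then $t^{a+a'}E\subset E_1+t^aE'$.

## 3. Jets with a twisted section of the adjoint bundle

**Proposition 3.1.** *Given $\mu_0,c\ge0$ and an integer $q\ge1$, there are integers $\Delta_0,m_0$ with the following property. Let $(S,0)$ be a chart at a bundle $P_0$ with $\mu_{\max}(V_0)\le\mu_0$ and $\Delta(P_0)\ge\Delta_0$. Let $m\ge m_0e$ be divisible by $m_0$. Then*
$$\{\gamma\in J_m(S)\mid V_\gamma(q)\text{ has a primitive section}\}$$
*has codimension greater than $cm$.*

We assume that this constructible set has codimension at most $cm$, and we bound $\Delta=\Delta(P_0)$. In this section, "bounded" and $O(\cdot)$ refer to constants depending only on $X,H,G,\mu_0,c,q$. By Fact 2.1(1) and Serre duality, $h^0$ and $h^2$ of twists of $V_0$ by line bundles of bounded degree are bounded. In particular,
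$$h^1(V_0)=\Delta+O(1),\qquad \ell(H^1(V_\gamma))\ge(\Delta-O(1))m.\tag{3.1}$$

Call an irreducible constructible set $Z\subset J_m(S)$ *thick* if its codimension is $O(m)$. Truncation of jets does not increase codimension. So, for bounded $a$, the image of a thick set in $J_{m/a}(S)$ is thick. We make this replacement a bounded number of times, and each time we rename $m/a$ as $m$. The integer $m_0$ is chosen so that all fractions of $m$ below are integers and all levels used are at least $e$.

By assumption, there is a thick $Z$ such that $V_\gamma(q)$ has a primitive section for all $\gamma\in Z$.

**Lemma 3.2.** *Let $Z$ be thick. Let $W$ be either $X$ or the normalization of an integral curve of bounded degree in $X$, and let $L$ be a line bundle on $W$. For general $\gamma\in Z$ and every $\psi\in H^0(W,V_\gamma\otimes L)$, the image of*
$$\operatorname{ad}\psi:H^1(W,V_\gamma)\to H^1(W,V_\gamma\otimes L)$$
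*has length $O(m)$. The constant is independent of $L$.*

*Proof.* The subspace $T_\gamma Z$ has codimension at most $\operatorname{codim}Z+e=O(m)$ in $\ker Df(\gamma)\subset A_m^e$. By Fact 2.2, its image in $H^1(X,V_\gamma)$ has codimension $O(m)$. If $W$ normalizes a curve $C$, then $H^1(C,V_\gamma)\to H^1(W,V_\gamma)$ is onto. So the cokernel of $H^1(X,V_\gamma)\to H^1(W,V_\gamma)$ has length at most $m\,h^2(V_0(-C))=O(m)$. In both cases, the image of $T_\gamma Z$ in $H^1(W,V_\gamma)$ has codimension $O(m)$.

Over a smooth dense open subset of $Z$, the spaces $H^0(W,V_\gamma\otimes L)$ form a vector bundle compatible with base change. There $\psi$ extends in every direction of $T_\gamma Z$. Hence $\operatorname{ad}\psi$ kills the image of $T_\gamma Z$. ∎

We first show that one section produces many.

**Lemma 3.3.** *After truncating $Z$ and increasing $q$ by a bounded amount, for general $\gamma\in Z$ there are $\psi_1,\dots,\psi_N\in H^0(V_\gamma(q))$ that form a basis at the generic point $\eta$ of $X$.*

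*Proof.* Trivialize $\mathcal O(1)$ at $\eta$. Let $\mathfrak a(\gamma,q)\subset V_{0,\eta}$ be the $\mathbb C(X)$-span of the reductions modulo $t$ of the sections of $V_\gamma(q)$. It is nonzero. Write $\gamma'$ for $\gamma$ modulo $t^{m/2}$. We claim that, for a bounded $l$ and general $\gamma$,
$$\mathfrak a(\gamma',q+l)\supset\mathfrak a(\gamma,q)+[\mathfrak a(\gamma,q),V_{0,\eta}].\tag{3.2}$$
Since $V_{0,\eta}$ is a simple Lie algebra, $N$ applications of (3.2) prove the lemma.

The first summand is clearly contained in the left side. For the second, take $\psi\in H^0(V_\gamma(q))$, with reduction $\psi_0$, and a general $C\in|lH|$. Fact 2.1(2), applied to the Harder–Narasimhan factors of $V_0$, gives $\mu_{\max}(V_0|_C)\le l\mu_0$ for large $l$. By Fact 2.1(3), there is a number $h=l^2H^2/2+O(l)$ such that a subsheaf of $V_0(l)|_C$ of rank $r$ has at most $rh$ independent sections. By Riemann–Roch, $\chi(V_0(l)|_C)=Nh-O(l)$. These constants do not depend on $l$.

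Consider the $A_m$-module
$$E=\{(\tau,\psi')\in H^0(C,V_\gamma(l))\oplus H^0(X,V_\gamma(q+l))\mid\psi'|_C=[\psi,\tau]\}.$$
Let $\delta:H^0(C,V_\gamma(l))\to H^1(X,V_\gamma)$ be the connecting map. A section $\tau$ occurs in a pair exactly when $\operatorname{ad}\psi(\delta\tau)=0$. So Lemma 3.2 gives
$$\ell(E)\ge m\,(Nh-O(l)).\tag{3.3}$$

Let $E^j\subset E$ consist of the pairs that vanish modulo $t^j$. Such a pair is $t^j$ times a pair of the same kind for $\gamma$ modulo $t^{m-j}$. Reducing the latter modulo $t$ embeds $E^j/E^{j+1}$ in the space of pairs $(\tau_0,\psi'_0)$ for $V_0$. The pairs with $\tau_0=0$ form a space of dimension $h^0(V_0(q))=O(1)$.

Suppose that, for each $j<m/2$, the sections $\tau_0$ coming from $E^j$ generate a subsheaf of rank less than $N$. Summing over all $j<m$ gives
$$\ell(E)\le m\,\bigl((N-\tfrac12)h+O(1)\bigr).$$
This contradicts (3.3) once $l$ exceeds a bounded constant. We fix such an $l$.

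Thus the $\tau_0$ generate $V_0(l)|_C$ generically for some $j<m/2$. The corresponding $\psi'_0$ lift modulo $t^{m/2}$, so they lie in $\mathfrak a(\gamma',q+l)$. Let $\mathcal A\subset V_0$ be the saturated subsheaf with this generic fibre; it does not depend on $C$. We have shown that $\operatorname{ad}\psi_0:V_0\to(V_0/\mathcal A)(q)$ vanishes at the general point of a general $C$. Hence it is zero, which proves (3.2). ∎

Next we show that almost all of $H^1(V_\gamma)$ comes from one curve of bounded degree.

**Lemma 3.4.** *There are a bounded $l$, a divisor $B\in|lH|$ and a thick set $Z$ such that $\ell(H^0(B,V_\gamma(l)))\ge(\Delta-O(1))m$ for all $\gamma\in Z$.*

*Proof.* Take $\psi_1,\dots,\psi_N$ as in Lemma 3.3. Let $s$ be the determinant of their Gram matrix for the Killing form, and let $(s_{ij})$ be the adjugate matrix. Then $s$ is a primitive section of $\mathcal O(l)\otimes A_m$, where $l=2qN$. The Casimir operator of the adjoint representation is the identity, so
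$$s\cdot\mathrm{id}=\sum_{i,j}s_{ij}\operatorname{ad}\psi_i\circ\operatorname{ad}\psi_j .$$
This holds at $\eta$, hence everywhere. By Lemma 3.2, the image of $s:H^1(V_\gamma)\to H^1(V_\gamma(l))$ has length $O(m)$. The kernel is a quotient of $H^0(B_s,V_\gamma(l))$, where $B_s$ is the zero scheme of $s$. So (3.1) gives a bounded $c'$ with
$$\ell(H^0(B_s,V_\gamma(l)))\ge(\Delta-c')m.\tag{3.4}$$

It remains to make $s$ independent of $t$ and $\gamma$. Put $u=h^0(\mathcal O(l))$. For a nonzero $s_0\in H^0(\mathcal O(l))$, let $Z(s_0)$ be the set of all pairs $(\gamma,s)$ that satisfy (3.4), with $\gamma\in J_m(S)$ and $s\equiv s_0$ modulo $t$. For some $s_0$ we have $\dim Z(s_0)\ge\dim Z-u$.

The divisors $B_s$ form a flat family, so $Z(s_0)$ is closed in an affine space by semicontinuity. It is stable under $t\mapsto\lambda t$. Therefore each of its components contains the pair formed by the constant jet and $s_0$. The $u(m-1)$ linear equations $s=s_0$ thus lower its dimension by at most $u(m-1)$. Take $B=\operatorname{div}(s_0)$, and replace $Z$ by a component of largest dimension of the resulting set. ∎

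**Lemma 3.5.** *There are a thick set $Z$, a curve $C$ normalizing an integral curve of bounded degree, and a bounded $d\ge1$, with the following property. For general $\gamma\in Z$ and any line bundle $L$ of bounded degree on $C$, both $H^0(C,V_\gamma\otimes L)$ and $H^1(C,V_\gamma\otimes L)$ have at least $\Delta/d-O(1)$ free summands.*

*Proof.* Let $E=H^0(B,V_\gamma(l))$ be as in Lemma 3.4. It has at most $h^0(V_0(l))+h^1(V_0)=\Delta+O(1)$ generators, and its length is at least $(\Delta-O(1))m$. Hence $\nu_{m/2}(E)\ge\Delta-O(1)$.

Write $B=B_1+\dots+B_d$ with integral curves $B_i$, allowing repetitions. The number $d$, the genera of the $B_i$ and their intersection numbers are bounded. The sheaf $\mathcal O_B$ is filtered with quotients $\mathcal O_{B_i}(-B_1-\dots-B_{i-1})$. By (2.1), for the normalization $C$ of some $B_i$ and some line bundle $L_0$ of bounded degree,
$$\nu_{m/2d}\bigl(H^0(C,V_\gamma\otimes L_0)\bigr)\ge\Delta/d-O(1).$$
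One pair $(C,L_0)$ works for general $\gamma$.

Cohomology on $C$ is computed by a single matrix over $A_m$, which we may take diagonal. A summand of its kernel of length greater than $m/2d$ corresponds to a column that vanishes modulo $t^{m/2d}$. After truncating $Z$ to level $m/2d$, we therefore have the assertion for $H^0$ and $L_0$.

By (2.1), twisting by a point changes the number of free summands of $H^0$ by at most $N$. Since $g(C)$ is bounded, any $L$ of bounded degree is reached from $L_0$ by boundedly many such twists. Finally, the diagonal form shows that the numbers of free summands of $H^0$ and $H^1$ differ by $\chi(C,V_0\otimes L)=O(1)$. ∎

*Proof of Proposition 3.1.* Take $Z$ and $C$ from Lemma 3.5. Choose a finite subset of $C$ on which no nonzero section of $V_0|_C$ vanishes identically. Let $c''m$ be the bound of Lemma 3.2 for $W=C$. Put $u=m/2N^2$, and fix a bounded integer $l\ge2N^2c''$. Take $\gamma$ so general that Lemma 3.2 applies to $\mathcal O_C(jp)$ for all $p$ in our finite set and all $0\le j\le Nl$.

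If $\Delta$ is large, there is a primitive $\psi\in H^0(C,V_\gamma)$. Choose $p$ in the finite set such that $\psi(p)$ is nonzero modulo $t$. Let $V_p\cong\mathfrak g\otimes A_m$ be the fibre of $V_\gamma$ at $p$, and let $z$ be a local coordinate at $p$. The *leading coefficient* of a section $\varphi$ of $V_\gamma(jp)$ is $(z^j\varphi)(p)\in V_p$.

**Claim 3.6.** *Let $\varphi$ be a section of $V_\gamma(jp)$ with leading coefficient $v$, where $0\le j\le Nl$. For every $x\in V_p$, the element $t^u[v,x]$ is the leading coefficient of a section of $V_\gamma((j+i)p)$ for some $1\le i\le l$.*

Consider the kernel of the composite
$$V_\gamma(lp)/V_\gamma\to H^1(C,V_\gamma)\xrightarrow{\operatorname{ad}\varphi}H^1(C,V_\gamma(jp)).$$
It has colength at most $c''m\le lu$. Filter it by pole order. For some $i$, its $i$-th graded piece has colength at most $u$ in $V_p$, and so contains $t^ux$. Let $\tau$ be an element of the kernel with pole order at most $i$ and leading coefficient $t^ux$. Then $[\varphi,\tau]\in V_\gamma((j+i)p)/V_\gamma(jp)$ lifts to a global section. This proves the claim.

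Since $\mathfrak g$ is simple, $V_p$ has a basis $v_1,\dots,v_N$ of elements obtained from $\psi(p)$ by fewer than $N$ successive brackets. Repeated use of the claim gives sections $\psi_1,\dots,\psi_N$ with poles of order at most $Nl$ and leading coefficients $t^{u_i}v_i$, where $u_i<Nu$. As $\sum u_i<m/2$, their determinant is not divisible by $t^{m/2}$. So their span contains $t^{m/2}V_\gamma$ at the generic point of $C$.

Because $[\mathfrak g,\mathfrak g]=\mathfrak g$, the cokernel of
$$(\operatorname{ad}\psi_i)_i:V_\gamma^{\oplus N}\to V_\gamma(Nlp)$$
is generically killed by $t^{m/2}$. Hence $t^{m/2}$ kills its $H^1$. The functor $H^1$ is right exact on a curve, so $t^{m/2}H^1(C,V_\gamma(Nlp))$ lies in the sum of the images of the maps $\operatorname{ad}\psi_i$. This sum has length at most $Nc''m$. Therefore $H^1(C,V_\gamma(Nlp))$ has at most $2Nc''$ free summands. By Lemma 3.5, $\Delta$ is bounded. ∎

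## 4. Singularities of the moduli stack

**Theorem 4.1.** *Fix $k$ and $\mu_0$. If $\mu_{\max}(V_0)\le\mu_0$ and $\Delta(P_0)$ is sufficiently large, then every chart $(S,0)$ at $P_0$ is, near $0$, a complete intersection of dimension $\rho+\Delta(P_0)-N\chi(\mathcal O_X)$ with $k$-rational singularities.*

*Proof.* We use the notation of Fact 2.2. That fact with $m=1$ gives $e-b=\rho-\chi(V_0)$, which is the asserted dimension. By Fact 2.1(1), $b\le b_0$ for a constant $b_0$ independent of $\Delta$. If $b=0$, then $S$ is smooth at $0$, so assume $b\ge1$.

Counting lengths in Fact 2.2 gives
$$\ell(\operatorname{coker}Df(\gamma))=\ell(H^2(V_\gamma))$$
for every jet $\gamma$. Both modules commute with truncation. Their quotients by $t^j$ therefore have equal lengths for all $j$, and so the two modules are isomorphic.

Put $g=\sum y_if_i$ and fix $y_0\ne0$. An $A_m$-point of $V(J_g)$ centred at $(0,y_0)$ is a pair $(\gamma,y)$ with $\gamma\in J_m(S)$ and $y\cdot Df(\gamma)=0$. As $y$ is nonzero modulo $t$, the cokernel of $Df(\gamma)$ has a free summand. So $H^2(V_\gamma)$ has one too. By Serre duality, $V_\gamma\otimes K_X$ has a primitive section.

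Choose $q$ and an inclusion $K_X\subset\mathcal O(q)$, and apply Proposition 3.1 with $c=2(k+b_0)+1$. For large $\Delta$, the pairs $(\gamma,y)$ above have codimension at least $cm$. By Fact 2.5(1),
$$\operatorname{lct}_{(0,y_0)}(J_g)\ge c\qquad\text{for all }y_0\neq0.\tag{4.1}$$
Since $g$ is homogeneous in $y$ and $\mathbb P^{b-1}$ is proper, we may shrink $S^+$ so that $\operatorname{lct}(J_g)\ge c$ on all of $S^+\times(\mathbb C^b\setminus0)$.

Suppose that $S$ has a component of codimension less than $b$. Then $Df$ has rank less than $b$ along it. So $V(J_g)$ has codimension at most $2b-2<c$ somewhere on $\{y\ne0\}$, which is impossible. Hence $S$ has pure codimension $b$. By Fact 2.5(2), $\tilde\alpha(g)\ge c/2>k+b$, and Fact 2.5(3) finishes the proof. ∎

**Corollary 4.2.** *Fix $n_1$. For large $\Delta$, the general point $P$ of every component of the stack of $\mu$-semistable $G$-bundles with invariant $\Delta$ satisfies $H^2(X,\operatorname{ad}P(-n_1))=0$.*

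*Proof.* Suppose not. Then $\operatorname{ad}P\otimes K_X(n_1)$ has a nonzero section along a whole component $S_1$ of a chart. Give $S_1$ the reduced structure, and take $0$ to be a general point of it. Then $S_1$ is smooth at $0$, of dimension at least $e-b_0$, and the section at $0$ extends over a neighbourhood in $S_1$. So $J_m(S_1)$ has codimension at most $b_0m$, and its points carry primitive sections of $V_\gamma\otimes K_X(n_1)$. After embedding $K_X(n_1)$ in some $\mathcal O(q)$, this contradicts Proposition 3.1. ∎

## 5. Restrictions of a general bundle to curves

From now on $X$ is of general type. We first fix all the constants.

**Setting 5.1.** Let $C_1,\dots,C_s$ be the curves contracted in the canonical model of $X$. The class $K_X$ is the sum of an ample $\mathbb Q$-divisor and a non-negative combination of these curves. So we can write
$$K_X\equiv\varepsilon H+\sum_{i=0}^sx_iC_i,\qquad\varepsilon>0,\quad x_i\ge0,\tag{5.1}$$
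where $C_0$ is a smooth curve of genus at least $2$.

Choose $n_0$ so that smooth curves in $|n_0H|$ have genus at least $3$. By Fact 2.1(1), there is $b\ge1$ such that $h^2(F(-n_0))\le b$ for all $\mu$-semistable sheaves $F$ of rank $N$ and degree $0$.

For an integer $n$, let $g$ be the genus of a smooth $B\in|nH|$, and put
$$a=\lfloor n/4N\rfloor,\qquad L=K_X(n_0+a).$$
As $n\to\infty$, we have $g\sim n^2H^2/2$ and $N\deg L|_B\sim n^2H^2/4$, and $h^0(\mathcal O(a))$ grows quadratically. So we can fix $n$ such that
$$g\ge2N^2,\qquad0\le N\deg L|_B<g-N,\qquad\frac{b(1+2N^2)\,n}{h^0(\mathcal O(a))}\le\frac\varepsilon4.\tag{5.2}$$
Finally, choose $n_1\ge\max(n,n_0)$ such that each $n_1H-C_i$ is linearly equivalent to an effective divisor.

Let $M$ be a component as in Theorem 1.5(1). For general $P\in M$, the group $H^2(\operatorname{ad}P(-C))$ then vanishes when $C$ is any of $0$, $C_i$, $n_0H$, $nH$.

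**Lemma 5.2.** *Let $u:V\to W$ be a nonzero map of vector bundles on $B$, with $\mu_{\min}(W)\ge0$ and $H^1(u)=0$. Then $\deg W\ge g-\operatorname{rk}W$.*

*Proof.* Let $Q$ be the cokernel of $u$ modulo torsion. Then $h^1(W)=h^1(Q)=h^0(Q^\vee\otimes\omega_B)$. Since $\mu_{\min}(Q)\ge0$, Fact 2.1(3) bounds this by $(\operatorname{rk}W-1)g$. On the other hand, $h^1(W)\ge\operatorname{rk}W\,(g-1)-\deg W$. ∎

**Proposition 5.3.** *For general $P\in M$, the bundle $V=\operatorname{ad}P$ has the following properties.*

*(1) $V|_{C_i}$ is semistable for $0\le i\le s$.*

*(2) For general $B\in|nH|$, we have $H^0(B,V\otimes L)=0$, and every subsheaf of $V|_B$ of rank strictly between $0$ and $N$ has degree at most $-g/2N$.*

*Proof.* If $H^2(V(-C))=0$, then restriction $\operatorname{Bun}_G(X)\to\operatorname{Bun}_G(C)$ is smooth at $P$, hence open near $P$. So (1) follows from Fact 2.3 and (T).

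The conditions in (2) are open in $(P,B)$. It therefore suffices to check them for a general $G$-bundle on a fixed smooth $B$. Its adjoint bundle $V$ is semistable.

A section $\varphi$ of $V\otimes L$ extends to all first-order deformations of the general bundle. So $\operatorname{ad}\varphi:V\to V\otimes L$ is zero on $H^1$. If $\varphi\ne0$, Lemma 5.2 gives $N\deg L|_B\ge g-N$, contrary to (5.2).

Next fix a rank strictly between $0$ and $N$, and consider subbundles $V'\subset V$ of that rank and of maximal degree. Apply generic smoothness to a dominant reduced component of the relative Quot scheme. This shows that some such $V'$ extends to all first-order deformations. Hence the natural map $V\to W=\mathcal Hom(V',V/V')$ is zero on $H^1$. The map itself is nonzero, because $\mathfrak g$ is simple. Also $W$ is a quotient of the semistable bundle $\mathcal End\,V$. Lemma 5.2 gives
$$-N\deg V'=\deg W\ge g-N^2\ge g/2.\qquad∎$$

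In particular, $V$ is a $\mu$-stable vector bundle, so $\operatorname{Aut}P$ is the centre of $G$. Let $M^\circ\subset M$ be a smooth dense open subset, open in the whole moduli scheme, on which all the above properties hold. The centre acts trivially on adjoint bundles. Hence there is a universal $\mathfrak g$-bundle on $X\times M^\circ$, and its Kodaira–Spencer map identifies $T_PM^\circ$ with $H^1(X,\operatorname{ad}P)$.

The map $P\mapsto\operatorname{ad}P$ from $M^\circ$ to the moduli scheme of stable vector bundles is unramified, because $V$ is a direct summand of $\mathcal End\,V$. So $M^\circ\to M^{\mu ss}$ has finite fibres. Choose a smooth projective compactification $Y\supset M^\circ$, with boundary a divisor $D$, to which this morphism extends. Let $\mathcal L$ be the pull-back to $Y$ of the ample bundle of Fact 2.1(5). It is semiample and big.

## 6. The canonical degree of curves in the compactification

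**Lemma 6.1.** *Over the generic point of each component of $D$ there is an étale neighbourhood $S\to Y$, on which the boundary is a smooth connected divisor $\{y=0\}$, with the following property. For some $e\ge1$, put $S'=\{t^e=y\}$. The universal $\mathfrak g$-bundle extends to a $\mu_e$-equivariant $\mathfrak g$-bundle on $(X\times S')\setminus\Sigma$, where $\Sigma\subset X\times\{t=0\}$ is closed and finite over $\{t=0\}$. Its fibres over $\{t=0\}$ are $\mu$-semistable, and $\mu_e$ acts faithfully on them.*

*Proof.* Let $O$ be the strict henselization of the local ring of the component, with uniformizer $y$ and fraction field $F$. By Fact 2.4, the universal bundle gives a point $x\in R(F)$. Its image in the projective scheme $R/\!/\Gamma$ extends to an $O$-point, which lies in an affine open subset. Let $R'$ be the preimage of this subset in $R$. Embed $R'$ as a closed invariant subscheme of a representation $W$ of $\Gamma=SL_w$. By semistable replacement [Mu2, Lemma 5.3], there is a finite extension $F'/F$ such that some $\Gamma(F')$-translate of $x$ is integral. This extension is cyclic and tamely ramified.

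We pass to completions and use the building of $\Gamma$ over $F'$, whose points are the norms on $F'^w$ of determinant one. Each point induces a norm on $W\otimes F'$. On an apartment, the condition $\|x\|\le1$ defines a rational polyhedron. The set where it holds is therefore closed and convex. This set is nonempty and Galois stable, so it contains a Galois-fixed point by the Bruhat–Tits fixed point theorem [BT].

By tameness, a Galois-invariant norm is diagonal in a basis defined over the completion of $F$. The polyhedron in the corresponding apartment is nonempty, so it has a rational point. We can approximate the basis by one defined over $F$. After translating $x$ by $\Gamma(F)$, we thus find $e$ and integers $a_i$ with sum zero such that
$$\operatorname{diag}(t^{a_1},\dots,t^{a_w})\cdot x\in R'(O[t]),\qquad t^e=y.$$
This point is equivariant for the homomorphism $\mu_e\to\Gamma$ given by $\zeta\mapsto\operatorname{diag}(\zeta^{a_i})$.

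Pull back the family from $R$, spread it out over $S'$, and let $\Sigma$ be the locus where it is not locally free. If a subgroup of $\mu_e$ acts trivially over $\{t=0\}$, the bundle descends to the quotient by that subgroup. So we may assume that the action is faithful. ∎

Let $Z\subset D$ be a closed subset, of codimension at least two in $Y$, that contains the singular points of $D$ and the points of $D$ not covered by these neighbourhoods.

**Setting 6.2.** Let $T\subset Y$ be a smooth projective curve that avoids $Z$ and meets $D$ transversally in finitely many points. Choose a finite cover $T'\to T$ by a smooth curve, of degree $d$, with the following ramification: at every point $p$ over $T\cap D$, the index is the integer $e=e_p$ of Lemma 6.1. A root of a suitable rational function provides such a cover.

Étale locally at $p$, the curve $T'$ is identified with the preimage of $T$ in $S'$. Hence we can make two gluing constructions.

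- The pull-back of the universal bundle and the extensions of Lemma 6.1 glue to a $\mathfrak g$-bundle on the complement $U$ of a finite set in $X\times T'$. Let $\mathcal V$ be its reflexive extension. It is self-dual, so $c_1(\mathcal V)\equiv0$. It is flat over $T'$, with torsion-free $\mu$-semistable fibres.
- The pull-backs of $T_{M^\circ}$ and of the bundles $T_{S'}$ glue to a vector bundle $\mathcal T$ on $T'$. By the ramification formula,
$$d\,K_Y\cdot T=-\deg\mathcal T-\sum_p(e_p-1).\tag{6.1}$$

Write $\pi$ for the projections to $T'$. For a divisor $C$ on $X$, put $\beta(C)=c_2(\mathcal V)\cdot(C\times T')$. The sheaves $R^2\pi_*\mathcal V$ and $R^2\pi_*\mathcal V(-n_0)$ are torsion. We put
$$\lambda=\ell\bigl(R^2\pi_*\mathcal V(-n_0)\bigr).$$

**Proposition 6.3.** *In Setting 6.2 we have $d\,K_Y\cdot T\ge\frac12\beta(K_X)-\lambda$.*

*Proof.* For $x\notin U$, let $U_x$ be the punctured spectrum of the local ring $\mathcal O_x$ of the threefold $X\times T'$. Put
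$$Q_x=H^1(U_x,\mathcal V)=H^2_x(\mathcal V),\qquad\ell_Q=\sum_x\ell(Q_x).$$
By local duality, $\ell_Q$ is the length of $\mathcal Ext^1(\mathcal V,\mathcal O)$. The derived dual of $\mathcal V$ has only the cohomology sheaves $\mathcal V$ and $\mathcal Ext^1(\mathcal V,\mathcal O)$. So $-\operatorname{ch}_3(\mathcal V)=\operatorname{ch}_3(\mathcal V)-\ell_Q$, that is, $\operatorname{ch}_3(\mathcal V)=\ell_Q/2$. Since $\pi_*\mathcal V=0$, the Grothendieck–Riemann–Roch theorem gives
$$\deg R^1\pi_*\mathcal V=-\tfrac12\beta(K_X)-\tfrac12\ell_Q+\ell(R^2\pi_*\mathcal V).\tag{6.2}$$
Here the degree of a coherent sheaf includes the length of its torsion.

Put $\mathcal H=R^1(\pi|_U)_*\mathcal V$. As $\mathcal V$ is reflexive, there is an exact sequence
$$0\to R^1\pi_*\mathcal V\to\mathcal H\to\bigoplus_xQ_x .$$
The Kodaira–Spencer maps of the $\mathfrak g$-bundles on $X\times M^\circ$ and on $(X\times S')\setminus\Sigma$ give a map $\mathcal T\to\mathcal H$. It is generically an isomorphism, hence injective.

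**Claim 6.4.** *The image of $\mathcal T$ in $Q_x$ has length at most $\frac12\ell(Q_x)$.*

Cup product and the Killing form give an $\mathcal O_x$-bilinear pairing
$$Q_x\times Q_x\to H^2(U_x,\mathcal O)=H^3_x(\mathcal O).$$
It is perfect by local duality. An isotropic submodule thus has at most half the length of $Q_x$. So it is enough to show that the Kodaira–Spencer classes $\alpha,\alpha'$ of any two local vector fields on $S'$ pair to zero.

Let $\mathrm{at}$ be the Atiyah class of the underlying vector bundle on $(X\times S')\setminus\Sigma$. This bundle extends to a coherent sheaf on the smooth variety $X\times S'$. Hence the class $\operatorname{tr}(\mathrm{at}\cup\mathrm{at})\in H^2(\Omega^2)$ extends across $\Sigma$. It therefore vanishes on $W\setminus\Sigma$ for every affine open set $W$. Contracting it with the two vector fields gives $\pm2\operatorname{tr}(\operatorname{ad}\alpha\cup\operatorname{ad}\alpha')$. Restriction to $U_x$ proves the claim.

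Let $\Lambda=R^1\pi_*\mathcal V+\mathcal T\subset\mathcal H$. By (6.2) and Claim 6.4,
$$\deg\mathcal T+\ell(\Lambda/\mathcal T)=\deg\Lambda\le-\tfrac12\beta(K_X)+\ell(R^2\pi_*\mathcal V).\tag{6.3}$$

Now choose a smooth $B_0\in|n_0H|$ with $B_0\times T'\subset U$. Put $\mathcal H_0=R^1\pi_*(\mathcal V|_{B_0\times T'})$. Restriction gives a map $\mathcal H\to\mathcal H_0$.

**Claim 6.5.** *The cokernel of $\mathcal T\to\mathcal H_0$ has length at least $e_p-1$ at $p$.*

Assume that $e=e_p>1$, and work over the completed local ring $O'=\mathbb C[[t]]$. All the objects there are $\mu_e$-equivariant. For an equivariant $O'$-module $E$, put $\bar E=E/O'E^{\mu_e}$. Say that an eigenvector $v$ has weight $j$, where $0\le j<e$, if it transforms like $t^{-j}$. If $E$ is free, then $\ell(\bar E)$ is the sum of the weights of $E/tE$.

Let $V_j$ be the part of weight $j$ of the fibre of $\mathcal V|_U$ over $p$. It is a direct summand of a $\mu$-semistable sheaf of degree $0$, so it has degree $0$ on $B_0$. The Killing form gives $\operatorname{rk}V_j=\operatorname{rk}V_{e-j}$ for $j\neq0$, and some such $V_j$ is nonzero. Hence $\sum_jj\operatorname{rk}V_j\ge e/2$.

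Compute the cohomology of $\mathcal V$ on $B_0\times\operatorname{Spec}O'$ by an equivariant complex $E^0\to E^1$ of free modules. Then $\bar{\mathcal H}_0$ is the cokernel of $\bar E^0\to\bar E^1$. Therefore
$$\ell(\bar{\mathcal H}_0)\ge-\sum_jj\,\chi(B_0,V_j)=(g(B_0)-1)\sum_jj\operatorname{rk}V_j\ge e .$$
The bundle $T_{S'}$ has a local basis formed by $\partial_t$ and invariant vector fields, and $t\partial_t$ is invariant. So the image of $\mathcal T$ in $\bar{\mathcal H}_0$ has length at most $1$. This proves the claim.

Finally, consider the exact sequence
$$R^1\pi_*\mathcal V\to\mathcal H_0\to R^2\pi_*\mathcal V(-n_0)\to R^2\pi_*\mathcal V\to0 .$$
It shows that the cokernel of $\Lambda\to\mathcal H_0$ has length at most $\lambda-\ell(R^2\pi_*\mathcal V)$. By Claim 6.5,
$$\sum_p(e_p-1)\le\ell(\Lambda/\mathcal T)+\lambda-\ell(R^2\pi_*\mathcal V).$$
Substituting this and (6.3) into (6.1) proves the proposition. ∎

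## 7. The Kodaira dimension of the moduli scheme

On a curve in $|nH|$, each obstruction produces about $n^2$ sections. The degree available to pay for them grows only linearly in $n$. This is the reason for the next estimate.

**Proposition 7.1.** *In Setting 6.2 we have $\lambda\le\frac\varepsilon4\beta(H)$.*

*Proof.* Let $p\in T'$ lie in the support of $R^2\pi_*\mathcal V(-n_0)$, and let $t$ be a local parameter at $p$. The stalk at $p$ has at most $b$ generators, by base change and the choice of $b$. If $m_p$ is the largest length of a cyclic summand of this stalk, then
$$\lambda\le b\sum_pm_p.\tag{7.1}$$
The module $H^2(\mathcal V(-n_0)/t^{m_p})$ has a free $A_{m_p}$-summand. By Serre duality and self-duality, $\mathcal V\otimes K_X(n_0)$ has a section $\varphi_p$ over $U$ modulo $t^{m_p}$ that is nonzero modulo $t$.

Choose $B\in|nH|$ general. Then $B\times T'\subset U$, each $\varphi_p|_B$ is primitive, and Proposition 5.3(2) holds at the general point of $T'$. Put $\mathcal W=\mathcal V|_{B\times T'}$, so that $c_2(\mathcal W)=n\beta(H)$. Put
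$$\mathcal R=R^1\pi_*(\mathcal W\otimes L).$$
We have $\pi_*(\mathcal W\otimes L)=0$. Hence $\deg\mathcal R=n\beta(H)$ and $\operatorname{rk}\mathcal R\le Ng$.

The same vanishing identifies the $t^{m_p}$-torsion of $\mathcal R_p$ with the module of sections of $\mathcal W\otimes L$ modulo $t^{m_p}$. Since $a<n$, the space $H^0(X,\mathcal O(a))$ restricts injectively to $B$. Its products with $\varphi_p$ therefore generate a free $A_{m_p}$-module of rank $h^0(\mathcal O(a))$. So
$$\ell(\mathcal R_{\rm tors})\ge h^0(\mathcal O(a))\sum_pm_p.\tag{7.2}$$

To bound $\mathcal R_{\rm tors}$ from above, put $\tau=\mu_{\max}(\mathcal W|_{\{x\}\times T'})$ for general $x\in B$. We show that
$$\tau\le\frac{2N}{g}\,n\beta(H).\tag{7.3}$$
Let $0=\mathcal W_0\subset\dots\subset\mathcal W_r=\mathcal W$ be the saturated filtration that induces the Harder–Narasimhan filtration on the general curve $\{x\}\times T'$. Let the $i$-th factor have rank $r_i$ and first Chern class $r_i\xi_i$. Put
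$$u_i=\xi_i\cdot(B\times\mathrm{pt}),\qquad v_i=\xi_i\cdot(\mathrm{pt}\times T').$$
Then $\tau=v_1>\dots>v_r$ and $v_r\le0$. The Hodge index theorem gives $\xi_i^2\le2u_iv_i$. By Proposition 5.3(2), the degree $d_j=\sum_{i\le j}r_iu_i$ is at most $-g/2N$ for $0<j<r$. Also $d_r=0$. By Fact 2.1(4),
$$-n\beta(H)=\operatorname{ch}_2(\mathcal W)\le\sum_ir_iu_iv_i=\sum_{j<r}d_j(v_j-v_{j+1})\le-\frac g{2N}\,\tau .$$
This proves (7.3).

The dual of $\mathcal R/\mathcal R_{\rm tors}$ is $\pi_*(\mathcal W\otimes\omega_B\otimes L^{-1})$. Evaluation at sufficiently many general points $x_i\in B$ embeds it in $\bigoplus_i\mathcal W|_{\{x_i\}\times T'}$. So its slope is at most $\tau$. Consequently
$$\ell(\mathcal R_{\rm tors})\le\deg\mathcal R+Ng\,\tau\le(1+2N^2)\,n\beta(H).$$
Combining this with (7.1), (7.2) and (5.2) proves the proposition. ∎

**Lemma 7.2.** *Let $Y$ be a smooth projective variety of dimension $r\ge2$, with a divisor $D$, a closed subset $Z$ of codimension at least two, and a semiample big line bundle $\mathcal L$. Suppose there is $\delta>0$ such that $K_Y\cdot T\ge\delta\,\mathcal L\cdot T$ for every smooth projective curve $T$ that avoids $Z$ and is transversal to $D$. Then $K_Y$ is big.*

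*Proof.* Let $u>0$ be a rational number such that $K_Y+u\mathcal L$ is big. Choose $\Theta\sim_{\mathbb Q}u\mathcal L$ such that $(Y,\Theta)$ is klt. By [BCHM], this pair has a log canonical model $\phi:Y\dashrightarrow Y_u$. The divisor $A=\phi_*(K_Y+\Theta)$ is ample, and $A^r=\operatorname{vol}(K_Y+u\mathcal L)$. Moreover, $\phi^{-1}$ is an open immersion outside a subset of $Y_u$ of codimension at least two.

For large divisible $q$, a general complete intersection of $r-1$ members of $|qA|$ is therefore a curve $T\subset Y$ to which the hypothesis applies. We get
$$q^{r-1}A^r=(K_Y+u\mathcal L)\cdot T\ \ge\ \delta\,\mathcal L\cdot T\ \ge\ \delta\,q^{r-1}(\mathcal L^r)^{1/r}(A^r)^{(r-1)/r}.$$
The last step is the Khovanskii–Teissier inequality on a common resolution. Hence $\operatorname{vol}(K_Y+u\mathcal L)\ge\delta^r\mathcal L^r>0$.

If $K_Y$ were not big, this volume would tend to zero as $u$ decreases to $\inf\{u\ge0\mid K_Y+u\mathcal L\text{ is big}\}$, by continuity of the volume. This contradicts the lower bound. ∎

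**Theorem 7.3.** *Let $X$ be of general type. Let $M$ be a component of the moduli scheme of $\mu$-stable $G$-bundles whose members satisfy* (T). *If some $P\in M$ has $H^2(\operatorname{ad}P(-n_1))=0$, with $n_1$ as in Setting 5.1, then $M$ is of general type. For large $\Delta$, this vanishing holds on every such component.*

*Proof.* Take $Y$, $D$, $Z$ and $\mathcal L$ as in Sections 5 and 6. We have $\dim Y\ge N(g-1)\ge2$, because $H^1(X,V)\to H^1(B,V)$ is onto for general $P$.

Let $T$ be as in Setting 6.2. The restriction of the reflexive sheaf $\mathcal V$ to $C_i\times T'$ is torsion-free. By Proposition 5.3(1), it is semistable on the general fibre over $T'$. So $\beta(C_i)\ge0$ by Fact 2.1(4), and (5.1) gives $\beta(K_X)\ge\varepsilon\beta(H)$. By Propositions 6.3 and 7.1,
$$d\,K_Y\cdot T\ \ge\ \frac\varepsilon2\beta(H)-\frac\varepsilon4\beta(H)=\frac\varepsilon4\beta(H).$$

The classifying map $T'\to M^{\mu ss}$ of $\mathcal V$ agrees with $T'\to Y\to M^{\mu ss}$ on a dense open set, hence everywhere. By Fact 2.1(5), $\beta(H)$ is a positive multiple of $d\,\mathcal L\cdot T$, with a constant independent of $T$. Lemma 7.2 now shows that $K_Y$ is big.

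The last assertion is Corollary 4.2. ∎

## References

- [Ba] V. Balaji, *Principal bundles on projective varieties and the Donaldson–Uhlenbeck compactification*, J. Differential Geom. 76 (2007).
- [BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
- [BDPP] S. Boucksom, J.-P. Demailly, M. Păun, T. Peternell, *The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension*, J. Algebraic Geom. 22 (2013).
- [BIS] D. Bejleri, G. Inchiostro, M. Satriano, *Root stack valuative criterion for good moduli spaces*, preprint, 2025.
- [BT] F. Bruhat, J. Tits, *Groupes réductifs sur un corps local I*, Publ. Math. IHÉS 41 (1972).
- [Bu] N. Budur, *Rational singularities, quiver moment maps, and representations of surface groups*, arXiv:1809.05180.
- [CDM] Q. Chen, B. Dirks, M. Mustață, *The minimal exponent and $k$-rationality for local complete intersections*, arXiv:2212.01898.
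- [CDMO] Q. Chen, B. Dirks, M. Mustață, S. Olano, *$V$-filtrations and minimal exponents for locally complete intersection singularities*, arXiv:2208.03277.
- [CKM] R. Cluckers, J. Kollár, M. Mustață, *The log canonical threshold and rational singularities*, arXiv:2202.08425.
- [Do] S. K. Donaldson, *Polynomial invariants for smooth four-manifolds*, Topology 29 (1990).
- [ELM] L. Ein, R. Lazarsfeld, M. Mustață, *Contact loci in arc spaces*, Compos. Math. 140 (2004).
- [FL] R. Friedman, R. Laza, *Higher Du Bois and higher rational singularities*, arXiv:2205.04729.
- [GH] J. Glas, M. Hase-Liu, *Terminal singularities of the moduli space of curves on low degree hypersurfaces and the circle method*, arXiv:2412.14923.
- [GL] D. Gieseker, J. Li, *Moduli of high rank vector bundles over surfaces*, J. Amer. Math. Soc. 9 (1996).
- [GS] T. Gómez, I. Sols, *Moduli space of principal sheaves over projective varieties*, Ann. of Math. 161 (2005).
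- [HL] D. Huybrechts, M. Lehn, *The geometry of moduli spaces of sheaves*, 2nd ed., Cambridge University Press, 2010.
- [La] G. Laumon, *Un analogue global du cône nilpotent*, Duke Math. J. 57 (1988).
- [Li] J. Li, *Kodaira dimension of moduli space of vector bundles on surfaces*, Invent. Math. 115 (1994).
- [Mu1] D. Mumford, *Rational equivalence of 0-cycles on surfaces*, J. Math. Kyoto Univ. 9 (1969).
- [Mu2] D. Mumford, *Stability of projective varieties*, Enseign. Math. 23 (1977).
- [Mus] M. Mustață, *Jet schemes of locally complete intersection canonical singularities*, Invent. Math. 145 (2001).
- [OG1] K. O'Grady, *Moduli of vector bundles on projective surfaces: some basic results*, Invent. Math. 123 (1996).
- [OG2] K. O'Grady, *Moduli of vector-bundles on surfaces*, arXiv:alg-geom/9609015.
- [Ra1] A. Ramanathan, *Stable principal bundles on a compact Riemann surface*, Math. Ann. 213 (1975).
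- [Ra2] A. Ramanathan, *Deformations of principal bundles on the projective line*, Invent. Math. 71 (1983).
- [RR] S. Ramanan, A. Ramanathan, *Some remarks on the instability flag*, Tôhoku Math. J. 36 (1984).
- [Y1] K. Yamada, *The Kodaira dimension and singularities of moduli of stable sheaves on some elliptic surfaces*, arXiv:1908.05027.
- [Y2] K. Yamada, *Perspective and open problems on birational properties and singularities of moduli scheme of sheaves on surfaces*, arXiv:2404.05549.
- [Z] K. Zuo, *Generic smoothness of the moduli spaces of rank two stable vector bundles over algebraic surfaces*, Math. Z. 207 (1991).
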